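\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathrm{md}}
\newcommand{\ecc}{\mathrm{ecc}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\cang}{\tilde\angle}

\begin{document}

\title{Eccentricity, Frames, and Euclidean Distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use comparison angles to define \(4n\) Lipschitz functions on an \(n\)-dimensional Alexandrov space. They locate the scales at which distance coordinates fail to separate points. We deduce that every \(n\)-dimensional Alexandrov space of nonnegative curvature embeds with distortion \(O(n\sqrt{\log n})\) in a Euclidean space of dimension \(O(n^3\log^3n)\). A similar statement holds for bounded sets under any lower curvature bound. Thus the distortion and the target dimension in the embedding theorems of Eriksson-Bique and of Zolotov can be taken polynomial in \(n\). This applies in particular to the quotient of \(\R^n\) by any closed group of isometries.
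\end{abstract}
\maketitle

The \textit{distortion} of an injective map \(\Phi\) between metric spaces is the number
\[\Lip(\Phi)\cdot\Lip(\Phi^{-1}),\]
and the \textit{Euclidean distortion} \(c_2(X)\) of a metric space \(X\) is the infimum of this number over all embeddings of \(X\) in Hilbert space. Let \(\mathcal A^n_k\) be the class of complete \(n\)-dimensional Alexandrov spaces, possibly with boundary, of curvature at least \(k\). It contains all complete Riemannian \(n\)-manifolds with \(\sec\geq k\), however collapsed. We are interested in the growth of
\[\mathcal D(n):=\sup\{c_2(X)\mid X\in\mathcal A^n_0\}.\]

In \cite{KN}, Khot and Naor found flat \(n\)-tori whose Euclidean distortion is at least a constant times \(\sqrt n\). For flat tori this is almost the worst case. Haviv and Regev \cite{HR} proved the upper bound \(O(n\sqrt{\log n})\), and Agarwal, Regev and Tang \cite{ART} lowered it to \(O(\sqrt{n\log n})\). Beyond tori the known bounds are far larger. Eriksson-Bique \cite{EB} embedded all complete flat \(n\)-orbifolds with distortion \(\exp(O(n^4\log n))\). He also treated bounded sets under two-sided curvature bounds, and conjectured that a lower bound is enough. Zolotov \cite{Z} proved this conjecture, so \(\mathcal D(n)\) is finite. Both arguments are inductive and lose a factor at each step. They leave open whether \(\mathcal D(n)\) is bounded by a polynomial. As far as we know, this was open even for the quotients of \(\R^n\) by finite orthogonal groups, which are studied in bi-Lipschitz invariant theory \cite{CIM}.

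Here we show that it is. Throughout, \(C\) and \(c\) denote positive absolute constants which may change from line to line.

\begin{theorem}\label{main}
Let \(n\geq2\), \(\kappa\geq0\), and \(X\in\mathcal A^n_{-\kappa^2}\). Then,
\begin{enumerate}[(1)]
\item Every subset of \(X\) of diameter at most \(D\) embeds in \(\R^N\) with distortion at most
\[C\left(n\sqrt{\log n}+\kappa D\sqrt n\right),\]
where \(N\leq C\left(n^3\log^3n+\kappa D\,n\log n\right)\).
\item If \(\kappa=0\), all of \(X\) embeds in \(\R^N\), \(N\leq Cn^3\log^3n\), with distortion at most \(Cn\sqrt{\log n}\). Together with \cite{KN}, this gives
\[c\sqrt n\leq\mathcal D(n)\leq Cn\sqrt{\log n}.\]
\end{enumerate}
\end{theorem}

Unless stated otherwise, we assume from now on that \(X\in\mathcal A^n_{-1}\). We write \(|xy|\) for distance, \(B(x,r)\) for an open ball, \(\cang pxq\) for the comparison angle at \(x\) in the hyperbolic plane, and \(t_+\) for \(\max\{t,0\}\). We put \(\m(t)=\cosh t-1\).

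We state our main estimate in terms of Pro's description \cite{Pro} of the critical points of Grove and Shiohama \cite{GS} by the quotient
\[e_{x,y}(p):=\frac{\m(|xp|)-\m(|xy|)}{\m(|yp|)}.\]
He calls \(\sup_pe_{x,y}(p)\) the eccentricity at \(x\) relative to \(y\). In a Riemannian manifold it is finite exactly when \(y\) is critical for the distance from \(x\), and it is then at most \(\cosh|xy|\) \cite[Proposition 4 and its proof]{Pro}. This test involves nothing but distances to the points \(p\). We may therefore apply it to finitely many points only, and measure by how much it fails. For a tuple \(F=(p_1,\ldots,p_j)\) of points different from \(x\) and \(y\), set
\begin{equation}\label{eccdef}
\varepsilon_i:=\frac{\m(|yp_i|)\,\bigl(e_{x,y}(p_i)-\cosh|xy|\bigr)_+}{\sinh|xy|\,\sinh|xp_i|},
\qquad
\ecc_F(x,y):=\Bigl(\sum_{i=1}^j\varepsilon_i^2\Bigr)^{1/2}.
\end{equation}
We also write \(d_F(x):=(|xp_1|,\ldots,|xp_j|)\in\R^j\). The tuples that we test against are the following.

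\begin{definition}\label{framedef}
A tuple \(F=(p_1,\ldots,p_j)\) of points outside an open set \(B\subset X\) is a \(j\)-\emph{frame} for \(B\) if for every \(z\in B\) and every \(i\leq j\),
\[\sum_{h<i}\bigl(\cos\cang p_hzp_i\bigr)_+^2\leq\frac1{10n}.\]
The empty tuple is a \(0\)-frame for every \(B\).
\end{definition}

A pair of nearby points which fails the test on a frame is separated by \(d_F\). A pair which nearly passes it produces a longer frame.

\begin{proposition}\label{key}
Let \(\eta:=1/(100\sqrt n)\). Let \(F\) be a \(j\)-frame for \(B(x,R)\), where \(0<R\leq1\), and suppose \(0<|xy|\leq R/(100n)\). Then:
\begin{enumerate}[(1)]
\item \(j\leq4n\).
\item \(|d_F(x)-d_F(y)|\geq\ecc_F(x,y)\,|xy|\).
\item If \(\ecc_F(x,y)\leq\eta\), then \((F,y)\) is a \((j+1)\)-frame for \(B(x,\eta|xy|)\).
\end{enumerate}
\end{proposition}

This suggests recording the scales at which frames become longer.

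\begin{definition}\label{radiusdef}
Let \(K:=10^6n^2\). The \(j\)-th \emph{frame radius} at \(x\in X\) is
\[\varrho_j(x):=\sup\{r\in(0,1/K]\mid B(x,r)\text{ has a \(j\)-frame}\},\]
where \(\sup\emptyset=0\).
\end{definition}

A frame for a set is a frame for each of its open subsets, so every \(\varrho_j\) is \(1\)-Lipschitz. Also \(\varrho_0\equiv1/K\), and \(\varrho_j\equiv0\) for \(j>4n\). Proposition \ref{key} will show that two nearby points \(x,y\) are separated by the coordinates of a frame, unless \(|xy|\) is within a polynomial factor of one of the numbers \(\varrho_j(x)\). This leaves \(O(n\log n)\) dyadic scales at each point, and we treat these with the heat kernel. The resulting maps are built independently of each other and placed in orthogonal factors. Their squared Lipschitz constants add, and no loss is compounded.

\begin{remark}
Parts (1) and (3) of Proposition \ref{key} descend from Gromov's lemma that critical points at very different distances lie in almost obtuse directions, and the frame radii are relatives of his corank \cite{Gr}. Frames are a one-sided version of the strainers of \cite{BGP}. Enlarging a configuration whenever distance coordinates fail is also the mechanism of \cite{Z}. What is specific to the present argument is that the test is measured in \(\ell^2\). This makes \(d_F\) Lipschitz with an absolute constant and allows the threshold \(\eta\sim n^{-1/2}\).

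The other ingredients are adapted from familiar sources. Heat kernel embeddings go back to \cite{BBG}, and Gaussian kernels are used for tori in \cite{HR}. Lemma \ref{cover} is a padded decomposition of the kind found in \cite{GKL}. Lemma \ref{whitney} is a variant of the constructions of Assouad \cite{As} and Seo \cite{Seo}.
\end{remark}

\subsection*{Examples}

\begin{example}
Let \(G\) be a closed subgroup of the isometry group of \(\R^n\). Then \(\R^n/G\) is an Alexandrov space of nonnegative curvature and dimension at most \(n\) \cite{BGP}. After taking the product with a Euclidean factor we may apply Part (2) of Theorem \ref{main}. We obtain a \(G\)-invariant map \(\Phi:\R^n\to\R^N\), \(N\leq Cn^3\log^3n\), with
\[\frac{c}{n\sqrt{\log n}}\,\inf_{g\in G}|x-gy|\leq|\Phi(x)-\Phi(y)|\leq\inf_{g\in G}|x-gy|.\]
The constants do not depend on \(G\). This covers all complete flat manifolds and orbifolds. It also covers spaces of unordered point configurations, and spaces of weighted graphs up to relabeling.
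\end{example}

\begin{example}
The linear dependence on \(\kappa D\) in Part (1) is necessary already for \(n=2\). There are finite covers of a fixed closed hyperbolic surface which are uniformly quasi-isometric to a family of expander graphs. The Euclidean distortion of such graphs is comparable to their diameter \cite{LLR}.
\end{example}

We do not determine the exact order of \(\mathcal D(n)\), and for flat tori the bound of \cite{ART} remains better than ours.

\begin{question}
Is \(\mathcal D(n)=n^{1/2+o(1)}\)?
\end{question}

Proposition \ref{key} is proved in Section \ref{framesec}. Section \ref{heatsec} constructs maps which separate points at one scale, and Section \ref{gluesec} shows how to combine local maps. Theorem \ref{main} is proved in Section \ref{proofsec}.

\section{Eccentricity and Frames}\label{framesec}

A point of \(X\) is regular if its tangent cone is isometric to \(\R^n\). Regular points are dense \cite{BGP}, and a segment with regular endpoints consists of regular points \cite{Pet1}. We first show that the directions of a frame satisfy a Bessel inequality, although their inner products are only bounded from above.

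\begin{lemma}\label{bessel}
Let \(F\) be a \(j\)-frame for a nonempty open set \(B\). Then \(j\leq4n\). Moreover, if \(B(x,\rho)\cup B(x',\rho)\subset B\) for some \(\rho>|xx'|/2\), then
\[|d_F(x)-d_F(x')|\leq2|xx'|.\]
\end{lemma}

\begin{proof}
Suppose first that \(j\leq5n\). Let \(z\in B\) be regular, and let \(u_i\in\R^n\) be the direction of any segment from \(z\) to \(p_i\). Angle comparison gives \(\langle u_h,u_i\rangle\leq\cos\cang p_hzp_i\). Write the Gram matrix of the \(u_i\) as
\[\Gamma=I+\Gamma_+-\Gamma_-,\]
where \(\Gamma_+\) and \(\Gamma_-\) contain the positive and negative parts of the off-diagonal entries. By Definition \ref{framedef}, the sum of the squares of the entries of \(\Gamma_+\) is at most \(2j/(10n)\leq1\). So \(\Gamma_+\) has operator norm at most \(1\). As \(\Gamma\) is positive semidefinite, \(\langle\Gamma_-v,v\rangle\leq2|v|^2\) for every \(v\in\R^j\). The entries of \(\Gamma_-\) are nonnegative, so with \(\bar v=(|v_1|,\ldots,|v_j|)\) we get
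\[|\langle\Gamma_-v,v\rangle|\leq\langle\Gamma_-\bar v,\bar v\rangle\leq2|v|^2.\]
Hence \(\Gamma\) has operator norm at most \(4\). Equivalently,
\begin{equation}\label{besselineq}
\sum_{i=1}^j\langle u_i,\xi\rangle^2\leq4|\xi|^2\qquad\text{for all }\xi\in\R^n.
\end{equation}
Summing over an orthonormal basis gives \(j\leq4n\). An initial part of a frame is a frame, and we have just excluded the length \(4n+1\). So \(j\leq4n\) and (\ref{besselineq}) hold for every frame.

For the second claim, by continuity we may assume that \(x\) and \(x'\) are regular. A unit speed segment \(\gamma\) between them lies in \(B\) and consists of regular points. By the first variation formula, the right derivative of \(|\gamma(t)p_i|\) is \(-\langle u_i,\gamma'(t)\rangle\) for a suitable direction \(u_i\) from \(\gamma(t)\) to \(p_i\). By (\ref{besselineq}), the Lipschitz curve \(d_F\circ\gamma\) has speed at most \(2\).
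\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{key}]
Part (1) is contained in Lemma \ref{bessel}. Put \(d=|xy|\), \(a_i=|xp_i|\) and \(b_i=|yp_i|\). Expanding (\ref{eccdef}) gives
\begin{equation}\label{expand}
\varepsilon_i=\frac{(\cosh a_i-\cosh d\,\cosh b_i)_+}{\sinh d\,\sinh a_i}.
\end{equation}
By convexity,
\begin{equation}\label{convex}
(a-b)\sinh b\leq\cosh a-\cosh b\leq(a-b)\sinh a\qquad\text{for }a,b\geq0.
\end{equation}
Thus \(\varepsilon_i\leq(a_i-b_i)_+/d\), which proves Part (2).

For Part (3) we need a converse. Every point of \(B(x,2d)\) has distance at least \(R/2\) from each \(p_i\), and \(\coth(R/2)\leq3/R\). Since \(d\leq R/200\), we have
\[\sinh a_i\leq\sinh(b_i+d)\leq\left(\cosh d+\frac{3\sinh d}R\right)\sinh b_i\leq1.1\sinh b_i.\]
By (\ref{expand}) and (\ref{convex}),
\[(a_i-b_i)\sinh b_i\leq\varepsilon_i\sinh d\,\sinh a_i+(\cosh d-1)\cosh b_i.\]
Dividing by \(\sinh b_i\), we find
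\begin{equation}\label{converse}
(a_i-b_i)_+\leq\left(2\varepsilon_i+\frac{2d}R\right)d.
\end{equation}
As \(j\leq4n\), the vector in \(\R^j\) all of whose entries equal \(2d/R\) has norm at most \(4\eta\). So if \(\ecc_F(x,y)\leq\eta\), the vector with entries \((a_i-b_i)_+\) has norm at most \(6\eta d\).

Now let \(z\in B(x,\eta d)\). Then \(0.99d\leq|zy|\leq1.01d\), and \(|d_F(z)-d_F(x)|\leq2\eta d\) by Lemma \ref{bessel}. Therefore
\[\Bigl(\sum_i(|zp_i|-b_i)_+^2\Bigr)^{1/2}\leq8\eta d.\]
The law of cosines and (\ref{convex}) give
\begin{align*}
\cos\cang p_izy&=\frac{\cosh|zp_i|-\cosh b_i}{\sinh|zp_i|\,\sinh|zy|}+\coth|zp_i|\,\tanh\frac{|zy|}2\\
&\leq\frac{(|zp_i|-b_i)_+}{|zy|}+\frac{2d}R.
\end{align*}
It follows that
\[\sum_i(\cos\cang p_izy)_+^2\leq(13\eta)^2<\frac1{10n}.\]
Since \(y\notin B(x,\eta d)\), the tuple \((F,y)\) is a frame for this ball.
\end{proof}

\section{Separation at a Single Scale}\label{heatsec}

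A set is \(\rho\)-separated if distinct points of it are at distance at least \(\rho\). By Bishop--Gromov comparison \cite{BGP}, a \(\rho\)-separated subset of a closed ball of radius \(R\) has at most
\begin{equation}\label{packing}
(1+4R/\rho)^n\,e^{n(2R+\rho)}
\end{equation}
points.

With its \(n\)-dimensional Hausdorff measure \(\mu\), the space \(X\) satisfies the condition \(\mathrm{RCD}(-(n-1),n)\) \cite{Pet2,ZZ,GKO}. Let \(P_t=e^{t\Delta}\) be its heat semigroup and \(h_t(x,\cdot)\) its heat kernel, which is a probability density. We quote two facts about such spaces. The first is Wang's log-Harnack inequality \cite{AGS}: for bounded Borel functions \(f\),
\begin{equation}\label{harnack}
P_tf(x)\leq\log P_t(e^f)(y)+\frac{|xy|^2}{4\int_0^te^{-2(n-1)\tau}\,d\tau}.
\end{equation}
The second is the moment estimate
\begin{equation}\label{moment}
\int_X|xz|^2\,h_t(x,z)\,d\mu(z)\leq2nt\,\frac{e^\theta-1}\theta,\qquad\theta=\tfrac23(n-1)t.
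\end{equation}
This is the space-time Wasserstein estimate of \cite{EKS}, applied to a Dirac measure at the times \(0\) and \(t\). For \(t\leq1/n\), the last term of (\ref{harnack}) is at most \(2|xy|^2/t\), and the right side of (\ref{moment}) is at most \(4nt\).

\begin{lemma}\label{heat}
Let \(0<s\leq1/\sqrt n\), and let \(U\subset X\) have diameter at most \(R\). There is a \(1\)-Lipschitz map \(g:X\to\R^N\), where \(N\leq Cn(R+\log(2+R/s))\), such that \(|g|\leq s\) and
\[|g(x)-g(y)|\geq s/5\qquad\text{whenever }x,y\in U\text{ and }|xy|\geq20\sqrt n\,s.\]
\end{lemma}

\begin{proof}
Write \(q_x=h_{s^2}(x,\cdot)\), and define \(\psi:X\to L^2(\mu)\) by \(\psi(x)=\frac s2\sqrt{q_x}\). The relative entropy of \(q_x\) with respect to \(q_y\) is the supremum of \(\int fq_x-\log\int e^fq_y\) over bounded \(f\). By (\ref{harnack}), it is at most \(2|xy|^2/s^2\). Relative entropy dominates \(\int(\sqrt{q_x}-\sqrt{q_y})^2\), so \(\psi\) is \(1\)-Lipschitz.

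Suppose \(|xy|\geq20\sqrt n\,s\). The balls of radius \(10\sqrt n\,s\) about \(x\) and \(y\) are disjoint. By (\ref{moment}), \(q_x\) has mass at most \(1/25\) outside the first, and \(q_y\) has mass at most \(1/25\) inside it. The Cauchy--Schwarz inequality on this ball and on its complement gives \(\int\sqrt{q_xq_y}\leq2/5\). Hence \(\|\psi(x)-\psi(y)\|\geq s/2\).

Let \(Y\) be a maximal \((s/100)\)-separated subset of \(U\). By (\ref{packing}) and the Johnson--Lindenstrauss lemma \cite{JL}, there is a \(1\)-Lipschitz map \(J:\psi(Y)\to\R^N\), with \(N\) as in the statement, which shrinks no distance by more than a factor \(2\). By Kirszbraun's theorem, \(J\) extends to a \(1\)-Lipschitz map on \(L^2(\mu)\). Put \(g=J\circ\psi-J(0)\). Then \(g\) is \(1\)-Lipschitz and \(|g|\leq s/2\). For \(x,y\in U\) as above, passing to nearest points of \(Y\) gives
\[|g(x)-g(y)|\geq\frac12\left(\frac s2-\frac s{50}\right)-\frac s{50}>\frac s5.\qedhere\]
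\end{proof}

\section{Gluing Local Maps}\label{gluesec}

For the rest of the paper, fix a nonempty bounded set \(A\subset X\) and put \(\delta:=1/(800n)\). A cover by balls may have multiplicity exponential in \(n\), which we cannot afford. We use the following instead.

\begin{lemma}\label{cover}
Let \(0<r\leq1\). There are families \(\mathcal U_1,\ldots,\mathcal U_m\), where \(m\leq Cn\log n\), each consisting of pairwise disjoint open sets of diameter at most \(r\), with the following property. For every \(x\in A\), at least \(m/4\) of the families have a member containing \(B(x,\delta r)\).
\end{lemma}

\begin{proof}
Put \(a=r/2\) and \(b=2\delta r=a/(200n)\). Let \(Y\) be a maximal \((a/2)\)-separated subset of \(X\). For \(y\in Y\), let \(w_y(x)=e^{-20n|xy|/a}\) if \(|xy|<a\), and \(w_y(x)=0\) otherwise. Let \(T_y\), \(y\in Y\), be independent exponential random variables of mean \(1\). Define \(U_y\) to be the interior of
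\[\{x\in B(y,a)\mid T_y/w_y(x)<T_{y'}/w_{y'}(x)\text{ for all }y'\neq y\},\]
where \(T/0=\infty\). These sets are disjoint and have diameter at most \(r\).

Fix \(z\in X\). Let \(w_y^-\) and \(w_y^+\) be the infimum and the supremum of \(w_y\) on \(B(z,b)\), and put \(W=\sum_yw^+_y\). If
\[T_y/w_y^-<T_{y'}/w^+_{y'}\qquad\text{for all }y'\neq y,\]
then \(B(z,b)\subset U_y\). This event has probability at least \(w_y^-/W\), and these events are disjoint for different \(y\). Call their union \(E_z\).

If \(|zy|<a-b\), then \(w_y^-\geq e^{-1/5}w_y^+\). By (\ref{packing}), there are at most \(32^n\) other points \(y\) with \(w_y^+>0\), and each of them has \(w_y^+\leq e^{1/5-20n}\). Maximality of \(Y\) gives \(W\geq e^{-10n}\), so together they contribute less than \(W/100\) to \(W\). Thus \(E_z\) has probability at least \(0.99\,e^{-1/5}>1/2\).

Now take \(m\) independent families of this kind, and let \(Z\) be a maximal \(\delta r\)-separated subset of \(A\). Call \(z\in Z\) bad if \(E_z\) occurs for fewer than \(m/4\) of the families. By Hoeffding's inequality, this has probability at most \(e^{-m/8}\). It depends only on the variables \(T_y\) with \(|zy|<r\). By (\ref{packing}), it therefore shares variables with at most \((Cn)^n\) of the other bad events.

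The Lov\'asz local lemma \cite{AS} says that finitely many events of probability at most \(p\), each independent of the collection of all but \(\ell\) of the others, can be avoided simultaneously if \(ep(\ell+1)\leq1\). So for a suitable \(m\leq Cn\log n\) there is an outcome with no bad point. Every ball \(B(x,\delta r)\) with \(x\in A\) lies in some \(B(z,b)\) with \(z\in Z\), and the lemma follows.
\end{proof}

In the next two proofs we use that a sum of \(L\)-Lipschitz maps, no two of which are nonzero at the same point, is \(2L\)-Lipschitz.

\begin{lemma}\label{glue}
Take families as in Lemma \ref{cover}, and let \(\sigma\leq\delta r\). Suppose each member \(U\) carries a \(1\)-Lipschitz map \(g_U:U\to\R^N\) with \(|g_U|\leq\sigma\). Then there is a \(1\)-Lipschitz map \(G:X\to\R^{mN}\) such that \(|G|\leq\sigma\) and
\[|G(x)-G(y)|\geq\frac1{12}\,\min_{U\ni x,y}|g_U(x)-g_U(y)|\]
whenever \(x\in A\) and \(|xy|\leq\delta r/2\).
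\end{lemma}

\begin{proof}
Let \(\chi_U=\min\{1,2\,\dist(\cdot,X\setminus U)/(\delta r)\}\). Extended by zero, \(\chi_Ug_U\) is \(3\)-Lipschitz on \(X\). Hence
\[G:=\frac1{6\sqrt m}\Bigl(\sum_{U\in\mathcal U_i}\chi_Ug_U\Bigr)_{i=1}^m\]
is \(1\)-Lipschitz, and \(|G|\leq\sigma\). If \(B(x,\delta r)\subset U\) and \(|xy|\leq\delta r/2\), then \(\chi_U(x)=\chi_U(y)=1\). For \(x\in A\) this happens in at least \(m/4\) of the families.
\end{proof}

The last lemma lets the scale vary from point to point. A number is \emph{dyadic} if it is an integer power of \(2\).

\begin{lemma}\label{whitney}
Let \(\varrho:X\to[0,1/K]\) be \(1\)-Lipschitz. For each dyadic \(r\leq1/K\), let \(G_r:X\to\R^N\) be a \(1\)-Lipschitz map with \(|G_r|\leq r\). Then there is a \(21\)-Lipschitz map \(H:X\to\R^{4N+1}\) such that for all \(x,y\in X\),
\[|H(x)-H(y)|\geq\tfrac14|G_r(x)-G_r(y)|\qquad\text{if }r\leq\varrho(x)<2r.\]
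\end{lemma}

\begin{proof}
Choose a \(4\)-Lipschitz function \(\beta:[0,\infty)\to[0,1]\) which equals \(1\) on \([1/2,3]\) and vanishes outside \((1/4,4)\). The map \(\beta(\varrho/r)G_r\) is \(5\)-Lipschitz and vanishes unless \(r/4<\varrho<4r\). For \(i=0,\ldots,3\), let \(H_i\) be the sum of these maps over all \(r=2^l\leq1/K\) with \(l\equiv i\pmod4\). At each point at most one term is nonzero, so \(H_i\) is \(10\)-Lipschitz. Put \(H=(\varrho,H_0,H_1,H_2,H_3)\).

Let \(r\leq\varrho(x)<2r\). If \(|\varrho(x)-\varrho(y)|\geq r/2\), the first coordinate gives the claim, because \(|G_r|\leq r\). Otherwise \(\beta(\varrho/r)=1\) at both \(x\) and \(y\), and one of the \(H_i\) agrees with \(G_r\) at both points.
\end{proof}

\section{Distortion Bound}\label{proofsec}

\begin{proof}[\bf Proof of Part 1 of Theorem \ref{main}]
If \(\kappa=0\), we may replace \(\kappa\) by \(1/D\), which only changes \(C\). After rescaling we may therefore assume \(\kappa=1\). Let \(A\) be the given set of diameter at most \(D\). We construct three kinds of maps.

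\smallskip
\emph{Frame maps.} Let \(1\leq j\leq4n\), and let \(r\leq1/K\) be dyadic. Apply Lemma \ref{cover} with \(r/4\) in place of \(r\), and put \(\tau=\delta r/(4\sqrt n)\). For a member \(U\) of one of the families, let \(U^+\) be its open \((r/4)\)-neighborhood. If \(U^+\) has a \(j\)-frame, choose one, \(F_U=(p_1,\ldots,p_j)\), and set
\[g_U(x):=\frac\tau2\left(\cos\frac{|xp_i|}\tau,\ \sin\frac{|xp_i|}\tau\right)_{i=1}^j\in\R^{2j}.\]
Otherwise set \(g_U=0\). By Lemma \ref{bessel}, \(g_U\) is \(1\)-Lipschitz on \(U\). Also \(|g_U|\leq\tau\sqrt n=\delta r/4\). When \(F_U\) exists,
\begin{equation}\label{chord}
|g_U(x)-g_U(y)|\geq\tfrac14|d_{F_U}(x)-d_{F_U}(y)|\qquad\text{for }x,y\in U,\ |xy|\leq\tau.
\end{equation}
Lemma \ref{glue} combines the \(g_U\) into a map \(G^j_r\). Lemma \ref{whitney}, applied to \(\varrho_j\) and the maps \(G^j_r\), gives a map \(H^j\).

\smallskip
\emph{Heat maps near the frame radii.} Let \(s\leq1/K\) be dyadic. Apply Lemma \ref{cover} with the radius \(400\sqrt n\,s/\delta\), which is at most \(1\). On each member take the map of Lemma \ref{heat}. Its target has dimension at most \(Cn\log n\). Lemma \ref{glue} gives a \(1\)-Lipschitz map \(\Psi_s\), with target of dimension at most \(Cn^2\log^2n\), such that \(|\Psi_s|\leq s\) and
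\begin{equation}\label{psisep}
|\Psi_s(x)-\Psi_s(y)|\geq\frac s{60}\qquad\text{if }x\in A\text{ and }20\sqrt n\,s\leq|xy|\leq200\sqrt n\,s.
\end{equation}
For \(1\leq j\leq4n\) and each integer \(l\) with \(1\leq2^l\leq200K\sqrt n\), apply Lemma \ref{whitney} to \(\varrho_j\) and the maps \(G_r=\Psi_{2^{-l}r}\). Call the result \(H^{j,l}\).

\smallskip
\emph{Heat maps at large scales.} For each dyadic \(s\) with
\[\frac1{40K^2\sqrt n}\leq s\leq\frac1{20\sqrt n},\]
let \(g_s\) be the map of Lemma \ref{heat} for \(U=A\). There are at most \(C\log n\) of these, and their targets have dimension at most \(Cn(D+\log n)\).

\smallskip
Let \(\mathcal H\) be the list of all the maps \(H^j\), \(H^{j,l}\) and \(g_s\). It has at most \(Cn\log n\) entries, and each is \(21\)-Lipschitz. We claim that for \(x,y\in A\) with \(0<d:=|xy|\leq1\),
\begin{equation}\label{claim}
\max_{H\in\mathcal H}|H(x)-H(y)|\geq\frac{cd}{\sqrt n}.
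\end{equation}
If \(d>K^{-2}\), this holds with \(H=g_s\), where \(s\) is the dyadic number with \(20\sqrt n\,s\leq d<40\sqrt n\,s\). So assume \(d\leq K^{-2}\). Then \(\varrho_0(x)\geq Kd\), and there is a largest \(j\in\{0,\ldots,4n\}\) with \(\varrho_j(x)\geq Kd\).

\underline{Case 1:} \(\varrho_{j+1}(x)\geq\eta d\).

Then \(j+1\leq4n\). Let \(s\) and \(r\) be the dyadic numbers with
\[100\sqrt n\,s\leq d<200\sqrt n\,s\qquad\text{and}\qquad r\leq\varrho_{j+1}(x)<2r.\]
We have \(s\leq\eta d\leq\varrho_{j+1}(x)<Kd\). Hence \(r=2^ls\) with \(1\leq2^l\leq200K\sqrt n\). By Lemma \ref{whitney} and (\ref{psisep}),
\[|H^{j+1,l}(x)-H^{j+1,l}(y)|\geq\frac s{240}\geq\frac{cd}{\sqrt n}.\]

\underline{Case 2:} \(\varrho_{j+1}(x)<\eta d\).

The single point \(y\) is a \(1\)-frame for \(B(x,\eta d)\), so \(j\geq1\). Let \(r\) be the dyadic number with \(r\leq\varrho_j(x)<2r\). Then \(d<2r/K\), and by the choice of \(K\),
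\[d\leq\min\left\{\tau,\ \frac{\delta r}8,\ \frac r{400n}\right\}.\]
Let \(U\) be any set used in the construction of \(G^j_r\) which contains \(x\) and \(y\). Then
\[B(x,r/4)\subset U^+\subset B(x,r/2).\]
Since \(r/2<\varrho_j(x)\), the frame \(F_U\) exists, and it is a frame for \(B(x,r/4)\). So Proposition \ref{key} applies with \(R=r/4\). If \(\ecc_{F_U}(x,y)\leq\eta\), Part (3) would give \(\varrho_{j+1}(x)\geq\eta d\), contrary to assumption. Therefore \(\ecc_{F_U}(x,y)>\eta\), and Part (2) and (\ref{chord}) give
\[|g_U(x)-g_U(y)|\geq\eta d/4.\]
By Lemmas \ref{glue} and \ref{whitney}, \(|H^j(x)-H^j(y)|\geq\eta d/192\). This proves (\ref{claim}).

Finally, let \(g_*\) be the map of Lemma \ref{heat} for \(U=A\) and \(s=1/(20\sqrt n)\), and define
\[\Phi:=g_*\oplus\frac1{\sqrt{n\log n}}\bigoplus_{H\in\mathcal H}H.\]
This map is \(C\)-Lipschitz. For \(x,y\in A\) with \(|xy|\leq1\), (\ref{claim}) gives
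\[|\Phi(x)-\Phi(y)|\geq\frac{c\,|xy|}{n\sqrt{\log n}}.\]
For \(x,y\in A\) with \(|xy|\geq1\), the first summand gives
\[|\Phi(x)-\Phi(y)|\geq\frac1{100\sqrt n}\geq\frac{|xy|}{100D\sqrt n}.\]
So \(\Phi|_A\) has the required distortion. The maps \(H^j\) and \(H^{j,l}\) have at most \(Cn^3\log^3n\) coordinates in total. The maps \(g_s\) and \(g_*\) have at most \(Cn(D+\log n)\log n\).
\end{proof}

\begin{proof}[\bf Proof of Part 2 of Theorem \ref{main}]
Fix \(o\in X\). By Part (1), there are \(N\leq Cn^3\log^3n\) and \(L\leq Cn\sqrt{\log n}\) such that for every integer \(i\geq1\) some map \(\Phi_i:B(o,i)\to\R^N\) satisfies \(\Phi_i(o)=0\) and
\[|xy|/L\leq|\Phi_i(x)-\Phi_i(y)|\leq|xy|.\]
Closed balls in \(X\) are compact. By the Arzel\`a--Ascoli theorem, a subsequence of the \(\Phi_i\) converges to a map defined on all of \(X\), and the limit satisfies the same inequalities.
\end{proof}

\begin{thebibliography}{99}

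\bibitem{ART} I. Agarwal, O. Regev and Y. Tang, \emph{Nearly optimal embeddings of flat tori}, APPROX/RANDOM 2020, LIPIcs \textbf{176} (2020).

\bibitem{AS} N. Alon and J. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab. \textbf{43} (2015), 339--404.

\bibitem{As} P. Assouad, \emph{Plongements lipschitziens dans \(\R^n\)}, Bull. Soc. Math. France \textbf{111} (1983), 429--448.

\bibitem{BBG} P. B\'erard, G. Besson and S. Gallot, \emph{Embedding Riemannian manifolds by their heat kernel}, Geom. Funct. Anal. \textbf{4} (1994), 373--398.

\bibitem{BGP} Yu. Burago, M. Gromov and G. Perelman, \emph{A. D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys \textbf{47} (1992), no. 2, 1--58.

\bibitem{CIM} J. Cahill, J. W. Iverson and D. G. Mixon, \emph{Towards a bilipschitz invariant theory}, Appl. Comput. Harmon. Anal. \textbf{72} (2024).

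\bibitem{EKS} M. Erbar, K. Kuwada and K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. \textbf{201} (2015), 993--1071.

\bibitem{EB} S. Eriksson-Bique, \emph{Quantitative bi-Lipschitz embeddings of bounded-curvature manifolds and orbifolds}, Geom. Topol. \textbf{22} (2018), 1961--2026.

\bibitem{GKO} N. Gigli, K. Kuwada and S. Ohta, \emph{Heat flow on Alexandrov spaces}, Comm. Pure Appl. Math. \textbf{66} (2013), 307--331.

\bibitem{Gr} M. Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. \textbf{56} (1981), 179--195.

\bibitem{GS} K. Grove and K. Shiohama, \emph{A generalized sphere theorem}, Ann. of Math. \textbf{106} (1977), 201--211.

\bibitem{GKL} A. Gupta, R. Krauthgamer and J. R. Lee, \emph{Bounded geometries, fractals, and low-distortion embeddings}, Proc. 44th IEEE FOCS (2003), 534--543.

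\bibitem{HR} I. Haviv and O. Regev, \emph{The Euclidean distortion of flat tori}, J. Topol. Anal. \textbf{5} (2013), 205--223.

\bibitem{JL} W. B. Johnson and J. Lindenstrauss, \emph{Extensions of Lipschitz mappings into a Hilbert space}, Contemp. Math. \textbf{26} (1984), 189--206.

\bibitem{KN} S. Khot and A. Naor, \emph{Nonembeddability theorems via Fourier analysis}, Math. Ann. \textbf{334} (2006), 821--852.

\bibitem{LLR} N. Linial, E. London and Y. Rabinovich, \emph{The geometry of graphs and some of its algorithmic applications}, Combinatorica \textbf{15} (1995), 215--245.

\bibitem{Pet1} A. Petrunin, \emph{Parallel transportation for Alexandrov space with curvature bounded below}, Geom. Funct. Anal. \textbf{8} (1998), 123--148.

\bibitem{Pet2} A. Petrunin, \emph{Alexandrov meets Lott--Villani--Sturm}, M\"unster J. Math. \textbf{4} (2011), 53--64.

\bibitem{Pro} C. Pro, \emph{Sagitta, lenses, and maximal volume}, arXiv:1408.5534 (August 2014).

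\bibitem{Seo} J. Seo, \emph{A characterization of bi-Lipschitz embeddable metric spaces in terms of local bi-Lipschitz embeddability}, Math. Res. Lett. \textbf{18} (2011), 1179--1202.

\bibitem{ZZ} H.-C. Zhang and X.-P. Zhu, \emph{Ricci curvature on Alexandrov spaces and rigidity theorems}, Comm. Anal. Geom. \textbf{18} (2010), 503--553.

\bibitem{Z} V. Zolotov, \emph{Bi-Lipschitz embeddings of SRA-free spaces into Euclidean spaces}, arXiv preprint (2019).

\end{thebibliography}

\end{document}
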